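\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{rem}{Remark}
\newtheorem*{quest}{Question}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\hgt}{ht}

\title{Topology and enumeration of the real \\ plane curves missed by patchworking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Combinatorial patchworking does not produce all isotopy types of real plane curves, even if one may multiply the degree by a constant: some curves of degree $d$ require patchworks of degree at least $c\,d\sqrt{\log d}$.
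For small $\alpha$ and any $K$, among the types of degree $d$ with at most $\alpha d^2$ ovals, only an exponentially small proportion can be patchworked in degree at most $Kd$.

\paragraph{Keywords:} Hilbert's sixteenth problem, T-curve, lattice polygon, nodal curve, rooted tree, analytic combinatorics.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

We compare two families of curves in the real projective plane: the nonsingular algebraic curves, and the T-curves given by Viro's combinatorial patchworking. The problem of how much of the first family is reached by the second goes back to Itenberg and Viro \cite{Ite95, IV96}.

It is known that some nonempty curves are not isotopic to a T-curve of the \emph{same} degree \cite{Ite95, G26}. This leaves open whether patchworking is universal up to a constant: is there a $K$ such that the ovals of every curve of degree $d$ are arranged like those of a T-curve of degree at most $Kd$? We first show that there is no such $K$. We then show that, for curves with a small density of ovals, failure is the rule.

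\subsection*{Combinatorics of the nests of a T-curve}

The ovals of a curve, ordered by inclusion, form a forest $F$. Write $t(F)$ for the least degree of a T-curve with this forest. We allow all lattice triangulations, primitive or not, convex or not. The first section fixes these notions.

In the second section we prove that $h$ nested lattice polygons enclose an area of order at least $h^2$, however far from convex they are. This gives a restriction on all T-curves.

\begin{thm}
The depths $h_1,\dots,h_k$ of mutually exterior nests of a T-curve of degree $d$ satisfy $h_1^2+\dots+h_k^2\leq 10^8d^2$.
\end{thm}

\subsection*{Topology of algebraic curves obtained by cabling}

The third section constructs algebraic curves through a sequence of singular ones. Each is a perturbation of a power of its predecessor, and its nodes record the choices that remain to be made at finer scales. Nests of different orders of depth can then coexist without their costs adding up, which the previous theorem forbids for T-curves.

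\begin{thm}
There is $c>0$ such that, for every large $d$, some nonsingular real curve of degree $d$ has a forest $F$ with
\[ t(F)\geq c\,d\sqrt{\log d}. \]
\end{thm}

\subsection*{Enumeration of the patchworked types}

In the fourth section we count the forests allowed by the restriction and those reached by the construction. They have different exponential growth rates.

\begin{thm}
There is $\alpha_0>0$ such that the following holds for all $0<\alpha\leq\alpha_0$ and $K\geq 1$. Among the isotopy types of nonsingular curves of degree $d$ with at most $\alpha d^2$ ovals, the proportion with $t(F)\leq Kd$ is at most $e^{-cd^2}$ for large $d$, where $c=c(\alpha,K)>0$.
\end{thm}

The last two theorems remain true for Viro's general patchworking when the cells have bounded area. We do not determine the proportion of T-curves when the number of ovals is unrestricted.

\section{Preliminary notions}

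\subsection{Forests of ovals and T-curves}

\paragraph{From the curve to the forest.}
An \emph{oval} is a two-sided circle in $\RP^2$. It bounds a unique disc, and two ovals are \emph{mutually exterior} if their discs are disjoint. A \emph{nest of depth $h$} is a sequence of $h$ ovals, each surrounding the next.

The ovals of a nonsingular curve are the vertices of a rooted forest $F$, where the parent of an oval is the smallest one surrounding it. Trees and forests are unlabelled and unordered. Together with the parity of the degree, $F$ determines the isotopy type of the curve. A subforest is \emph{initial} if it contains all ancestors of its vertices.

The \emph{height} $\hgt(O)$ of an oval is the largest depth of a nest starting with $O$, so empty ovals have height $1$. Let $n_h$ be the number of ovals of height $h$. This sequence is non-increasing. We shall compare the two quantities
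\[
D(F)=\max_{h\geq 1}\, h\sqrt{n_h}
\qquad\text{and}\qquad
\Phi(F)=\max \sum_i \hgt(O_i)^2 ,
\]
where the second maximum is over the families $(O_i)$ of mutually exterior ovals.

\paragraph{From the triangulation to the T-curve.}
Take a triangulation, with vertices in $\Z^2$, of the triangle with corners $(0,0)$, $(d,0)$, $(0,d)$, and give a sign to each vertex. Reflections in the axes extend the triangulation to the diamond $\Diamond=\{|x|+|y|\leq d\}$. The vertex $(\epsilon i,\epsilon' j)$ receives the sign of $(i,j)$ multiplied by $\epsilon^i\epsilon'^j$.

In each triangle, join the midpoints of the edges whose ends have opposite signs. Gluing opposite points of $\partial\Diamond$ yields a curve in $\RP^2$, called a \emph{T-curve of degree $d$}. When the triangulation is convex, Viro's theorem \cite{Vir84, IV96} says that this curve is isotopic to an algebraic curve of degree $d$. We shall never assume convexity.

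\begin{rem}[Earlier comparisons]
Itenberg \cite{Ite95} found restrictions on maximal primitive T-curves, and showed that in large degree some nonempty isotopy types are not given by primitive T-curves of the same degree. Geiselmann et al.\ \cite{G26} showed that this happens in degree $8$ and not before, answering a question of \cite{IV96}.

In the other direction, Orevkov and Kharlamov \cite{OK00} proved that algebraic curves and T-curves of degree $d$ both have $\exp(\Theta(d^2))$ isotopy types. So the total numbers of types cannot rule out universality up to a constant.
\end{rem}

\subsection{Brusotti's theorem}

A \emph{diagram} is a compact curve in $\R^2$ whose only singularities are transverse crossings of two branches, called \emph{nodes}. Diagrams are considered up to isotopy.

A real polynomial $f(x,y)$ is \emph{admissible} if its top homogeneous part is positive definite and the real singular points of $\{f=0\}$ are nondegenerate saddles of $f$. A diagram \emph{has degree $m$} if it is the real zero set of an admissible polynomial of degree $m$ which is irreducible over $\C$. We use the theorem of Brusotti \cite{Bru21} in the following form.

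\begin{Lem}[Independence of the nodes]\label{brusotti}
Let $f=f_1\cdots f_k$ be admissible of degree $m$, where the $f_i$ are real, irreducible over $\C$ and pairwise non-proportional. Let $S$ be its set of real nodes.
\begin{enumerate}
\item The evaluation map $\R[x,y]_{\leq m}\to\R^S$ is onto.
\item An arbitrarily small perturbation of $f$ in degree $m$ can keep each node or smooth it in either way, as prescribed.
\item Join $i$ to $j$ when a node of $\{f_i=f_j=0\}$ is smoothed. If the resulting graph is connected, every sufficiently small such perturbation is irreducible over $\C$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\pi\colon\tilde C\to C$ be the normalization of the complex projective curve, and $\mathfrak c$ its conductor ideal. Adjunction gives $\mathfrak c(m)=\pi_*\omega_{\tilde C}(3)$, whose $H^1$ vanishes. So forms of degree $m$ surject onto $\mathcal O_C/\mathfrak c$, which is supported at the singular points. Taking real parts gives 1.

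A polynomial $g$ near $f$ has a unique complex critical point near $a\in S$, and this point is real. Its critical value $v_a(g)$ is a smooth function of $g$, whose differential at $f$ is evaluation at $a$. Thus $(v_a)_{a\in S}$ is a submersion at $f$, which gives 2.

Suppose that reducible perturbations $g_nh_n$ tend to $f$. After normalizing and extracting, $g_n$ and $h_n$ tend to complementary products of the $f_i$. These two products cross transversally at some smoothed node $a$. Then $g_n$ and $h_n$ have a common complex zero near $a$, so $v_a(g_nh_n)=0$. This contradiction gives 3.
\end{proof}

\section{Combinatorics: the area of a nest}

\subsection{Nested lattice polygons}

A \emph{lattice polygon} is a simple closed polygonal curve with vertices in $\Z^2$.

\begin{Prop}\label{area}
Let $P_1,\dots,P_h$ be disjoint lattice polygons, each surrounding the next. Then $P_1$ encloses an area at least $10^{-7}h^2$.
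\end{Prop}

\begin{rem}[Area versus convex hull]
The analogous bound for a bounding rectangle is the classical nested triangles argument of graph drawing \cite{DLT84}. It does not suffice here, because the convex hulls of mutually exterior nests may overlap heavily.
\end{rem}

Since a lattice polygon encloses an area at least $\frac12$, we may assume $h\geq 6$. Let $\Omega_i$ be the closed region bounded by $P_i$, and put
\[
r=\lfloor h/2\rfloor,\qquad \gamma=P_{r+1},\qquad q=\frac{r-1}{37}\geq\frac{h}{148}.
\]
An \emph{integral form} is a nonzero linear form with integer coefficients. We write $\osc_\beta u=\max_\beta u-\min_\beta u$.

\begin{Lem}[Turning around an exterior point]\label{turn}
Let $z\notin\Omega_1$ and let $u$ be an integral form. Suppose that an arc $\beta\subset\gamma$ lies in the half-plane $H=\{u\geq u(z)\}$ and has its ends on $\partial H$, on opposite sides of $z$. Then $\osc_\beta u>r-1$.
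\end{Lem}

\begin{proof}
For $1\leq i\leq r$, let $W_i$ be the component of $z$ in $H\setminus\Omega_i$. The arc $\beta$ lies in $\Omega_i$ and separates $z$ from infinity in $H$. So $W_i$ is bounded, and the maximum $u_i$ of $u$ on its closure satisfies $u(z)<u_i\leq\max_\beta u$. This maximum is attained at a point $w\in P_i$.

If $w$ is a vertex, then $u_i$ is an integer. If $w$ is interior to an edge, then $W_i$ contains an open half-disc centred at $w$. This forces $u$ to be constant along the edge, and $u_i$ is again an integer.

For $i<r$, the closure of $W_i$ is connected and avoids $\Omega_{i+1}$. It therefore lies in $W_{i+1}$, which is open in $H$, so $u_{i+1}>u_i$. Hence $u_r\geq u_1+r-1>u(z)+r-1$.
\end{proof}

Let $(x,y)$ be the coordinates in some basis of $\Z^2$. The \emph{span} of an arc $\beta$ is $\osc_\beta x$, and its \emph{thickness} is $\min_{s\in\R}\osc_\beta(y-sx)$.

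\begin{Lem}[A thick arc forces area]\label{thick}
Let $\beta\subset\gamma$ be an arc of span $a$ and thickness $b$, with $0<a,b\leq q$. Then the part of $\Omega_1$ lying in the convex hull of $\beta$ has area at least $\pi ab/256$.
\end{Lem}

\begin{proof}
\emph{1/ Normalization.}
Let $s$ realize the thickness. We measure lengths and angles in the coordinates $X=x/a$ and $Y=(y-sx)/b$. The arc then lies in a unit square and touches both vertical sides.

By minimality of $s$, some point of $\beta$ is at vertical distance at least $\frac12$ from the line through two such contact points. The three points span a triangle of area at least $\frac14$ and perimeter at most $4$. So the convex hull of $\beta$ contains a disc of radius $\frac18$. The concentric disc of radius $\frac1{16}$ has area $\pi ab/256$ in the original coordinates, and it suffices to show that it lies in $\Omega_1$. Suppose that one of its points $z$ does not.

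\emph{2/ The arc turns around $z$.}
Let $[\psi_0,\psi_1]$ be the range of a continuous determination of the argument of $p-z$, for $p\in\beta$. The arc stays within distance $\sqrt2$ of $z$, and its convex hull contains the disc of radius $\frac1{16}$ around $z$. Projecting on the direction opposite to $\frac12(\psi_0+\psi_1)$ gives
\[
\psi_1-\psi_0\geq\pi+2\arcsin\frac{1}{16\sqrt2}>\pi+\frac1{12}.
\]
So for each $\theta\in[\psi_0,\psi_0+\frac1{12}]$ there is a subarc along which the argument runs between $\theta$ and $\theta+\pi$ without leaving this interval. Lemma \ref{turn} therefore applies to every integral form whose gradient lies in a certain sector of angle $\frac1{12}$.

\emph{3/ A short form in this sector.}
The gradients of the integral forms are the nonzero points of the lattice generated by $(a,0)$ and $(sa,b)$. This lattice meets every disc of radius $q$. The sector contains such a disc centred at distance $25q$ from the origin, hence the gradient of an integral form $u$ of norm at most $26q$. Then $\osc_\beta u\leq 26\sqrt2\,q<r-1$, contradicting Lemma \ref{turn}.
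\end{proof}

\begin{proof}[Proof of Proposition \ref{area}]
\emph{1/ Choice of a basis.}
The \emph{lattice width} of an arc is the infimum of its oscillations over all integral forms. Both lattice width and thickness vary continuously when a polygonal arc is lengthened at one end. Indeed, they are monotone upper semicontinuous functions of the convex hull, and they are continuous on convex bodies and on segments of a fixed direction.

For every integral form, the maxima on the $P_i$ are distinct integers. So the lattice width of $\gamma$ is at least $h-r\geq q$, and some arc $\beta\subset\gamma$ has lattice width exactly $q$. Its hull has nonempty interior, so this width is attained by a primitive form. Choose a basis of $\Z^2$ in which that form is $x$. If $k$ is the integer nearest to $s\in\R$, then
\[
q\leq\osc_\beta(y-kx)\leq\osc_\beta(y-sx)+q/2 .
\]
Thus $\beta$ has span $q$ and thickness at least $q/2$.

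\emph{2/ Cutting the arc.}
Cut $\beta$ into consecutive arcs of thickness $q/2$. If a thinner arc remains at the end, lengthen it backwards until its thickness is $q/2$. There are finitely many pieces, and their projections cover an interval of length $q$ on the $x$-axis.

Take a minimal subcover, and keep either its even or its odd intervals. This gives intervals with disjoint interiors and total length at least $q/2$. Applying Lemma \ref{thick} to the corresponding pieces, we find that the area of $\Omega_1$ is at least $\pi q^2/1024\geq 10^{-7}h^2$.
\end{proof}

\subsection{The restriction on patchworked curves}

\begin{Thm}\label{restriction}
The forest $F$ of a T-curve of degree $d$ satisfies $\Phi(F)\leq 10^8d^2$.
\end{Thm}

\begin{proof}
\emph{1/ Unfolding.}
The reflections in the sides of $\Diamond$ generate a group which preserves $\Z^2$ and tiles the plane by copies of $\Diamond$. For $g$ in this group and $z\in\Diamond$, send $gz$ to the class of $\det(g)\,z$ in $\RP^2$. This map preserves area locally, and it is a covering away from the two points of $\RP^2$ given by the corners of $\Diamond$.

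Consider mutually exterior ovals. A disc which avoids these two points lifts homeomorphically to the plane. A nest of depth $h$ in it lifts to nested polygons with vertices in $\frac12\Z^2$, so the disc has area at least $10^{-7}h^2/4$. The discs are disjoint and the total area is $2d^2$. These ovals therefore contribute at most $8\cdot10^7d^2$.

\emph{2/ The remaining ovals.}
At most two ovals remain. Every vertex of the triangulation other than the origin has a neighbour with a smaller value of $|x|+|y|$. So any two vertices are joined by a path of at most $2d$ edges, each meeting the curve at most once. Every oval has vertices on both of its sides, so every nest has depth at most $2d$. The remaining ovals thus contribute at most $8d^2$.
\end{proof}

In Viro's general method, the triangulation is replaced by a subdivision into convex lattice cells, each carrying the chart of a nondegenerate curve with that Newton polygon.

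\begin{Cor}[Cells of bounded area]\label{cells}
If all cells have area at most $A$, the forest of the patchworked curve of degree $d$ satisfies $\Phi(F)\leq C(A)\,d^2$.
\end{Cor}

\begin{proof}
Harnack's inequality and the lattice lengths of the sides bound the number of components of a chart. So each closed cell of $\Diamond$ meets at most $k=k(A)$ components of the curve. There are then $O(kd^2)$ ovals, and the path argument above shows that nests have depth $O(kd)$.

Lift a nest $O_1,\dots,O_h$ whose disc avoids the corners. For $k<i\leq h-k$, the union of the cells meeting $O_i$ has connected interior and lies strictly between $O_{i-k}$ and $O_{i+k}$. Its outer boundary is a lattice polygon surrounding $O_i$. This gives $\lfloor (h-1)/2k\rfloor$ nested lattice polygons inside $O_1$. We apply Proposition \ref{area} when $h>2k$. The shallower nests contribute $O(k^3d^2)$ in total.
\end{proof}

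\section{Real algebraic curves: construction by cabling}

In this section we realize any forest $F$ in degree $O(D(F))$. We first describe the diagrams obtained by perturbing a power of an irreducible polynomial. We then explain how a small diagram encodes a large forest, and finally we iterate. Creating nests by perturbing a multiple curve is a classical idea, which goes back to Wiman \cite{Wim23}.

We fix $\lambda=32$. All implied constants in this section are absolute.

\subsection{Cables, tangles and curls}

\paragraph{Cables.}
An \emph{$M$-cable} of a diagram is obtained by replacing each edge with $M$ parallel strands, and each node $\{xy=0\}$ with
\[
\bigcup_{k=1}^{M}\{xy=\varepsilon(k-\nu)\}.
\]
Here $\varepsilon$ is small, and the \emph{parameter} $\nu\in\{\frac12,1,\frac32,\dots,M+\frac12\}$ is chosen at each node. One node survives when $\nu$ is an integer, and none otherwise. Exchanging the two pairs of opposite corners replaces $\nu$ with $M+1-\nu$.

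\paragraph{Tangles.}
A \emph{tangle} is a piece of diagram in a rectangle, with its ends on the vertical sides, in general position with respect to vertical lines. Its \emph{events} are its nodes and vertical tangencies. Its \emph{width} is the largest number of its points on a vertical line. Tangles are composed from left to right. A \emph{cap} joins two adjacent left ends, and a \emph{cup} joins two adjacent right ends.

On $\lambda$ strands, let $\X_i$ be the tangle with one node between the strands $i$ and $i+1$. Its two smoothings are the trivial tangle and a tangle $\E_i$ made of a cap and a cup. A \emph{word} is a product of letters $\X_i$ and $\E_i$. It is classical that every tangle with $\lambda$ ends on each side, without nodes or closed components, is isotopic to a product of the $\E_i$ (see \cite{Kau90}).

For $k$ even with $2\leq k\leq\lambda$, we need two more tangles.
\begin{itemize}
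\item $A_k$ goes from $\lambda$ ends to $k$ ends, and has caps on $(k,k+1),\dots,(\lambda-2,\lambda-1)$.
\item $B_k$ goes from $k$ ends to $\lambda$ ends, and has cups on $(k+1,k+2),\dots,(\lambda-1,\lambda)$.
\end{itemize}
In $B_kA_k$ the last strand merely zigzags, so this tangle is trivial.

\begin{Lem}\label{words}
Consider a tangle with $\lambda$ ends on each side, of width $\lambda$, with $L$ events, and meeting every vertical line. It is isotopic to a word of length $O(L)$.
\end{Lem}

\begin{proof}
Cut the tangle into slices with one event each, and insert the appropriate $B_kA_k$ at each cut. It becomes a product of $L$ factors $A_kSB_{k'}$, where $S$ is a slice. These factors belong to a finite list.

If $S$ is a cap or a cup, the factor has no nodes or closed components, so it is a word. If $S$ is a node between the strands $i$ and $i+1$, the factor is $(A_kB_k)\X_i$, which is a word too.
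\end{proof}

The next lemma is where irreducibility matters. It allows a number of letters of order $m^2$, distributed among the edges as unevenly as we like.

\begin{Lem}[Algebraic cabling]\label{cabling}
Let $\Gamma$ be a nonempty diagram of degree $m$ with $\delta$ nodes. In a $\lambda$-cable of $\Gamma$, insert words of total length $L$ along the edges. If $\delta+2L+2\leq m^2/2$, the resulting diagram has degree $\lambda m$.
\end{Lem}

\begin{proof}
\emph{1/ Interpolation.}
Write $\Gamma=\{f=0\}$, and let $\nu_a$ be the parameter of the node $a$ in local coordinates where $f=xy$. Choose disjoint short arcs of $\Gamma$, one for each letter at the required place, and one spare arc.

We pick two points on each arc so that evaluation at these points and at the nodes is onto, on polynomials of degree at most $m$. Lemma \ref{brusotti} deals with the nodes, and we add the other points one at a time. The kernel of the conditions already imposed has dimension at least $2$, so it contains a polynomial which is not a multiple of $f$. As $f$ is irreducible, this polynomial vanishes identically on no arc. We take the next point where it is nonzero.

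Choose $p_1,\dots,p_\lambda$ of degree at most $m$, with $p_k(a)=\nu_a-k$ at each node, and with the values $k$ and $-k$ at the two points of each arc. Add to each $p_k$ a small generic combination of $\partial_xf$ and $\partial_yf$. These two polynomials vanish at the nodes and have no other common zero on $\Gamma$. By Sard's theorem, the differences $p_k-p_l$ then have simple zeros on $\Gamma$, and distinct pairs $\{k,l\}$ give distinct zeros.

\emph{2/ Nearby curves.}
Recall that the critical values $(v_a)$ form a submersion at $f$. So there is a smooth path $f_k^t=f+tp_k+O(t^2)$ along which $v_a=0$ for every node with $\nu_a=k$. Take $t>0$ small. Each $f_k^t$ is then irreducible, since this is an open condition.

In a fixed small disc around a node $a$, the differences $f_k^t-f_l^t$ do not vanish, and the critical values are $t(\nu_a-k)+O(t^2)$. So the curves $\{f_k^t=0\}$ are disjoint there, and form the local model with parameter $\nu_a$.

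Outside these discs they are normal graphs over $\Gamma$, of heights $-tp_k/|\nabla f|+O(t^2)$ in the $C^1$ sense. They cross transversally, two at a time, near the zeros of the $p_k-p_l$. Hence $f_1^t\cdots f_\lambda^t$ is admissible.

\emph{3/ Smoothing.}
The order of the $\lambda$ graphs is reversed between the two points of each chosen arc. So every two of the curves cross over this arc, and for each $i$ some crossing occurs between the positions $i$ and $i+1$.

Over the arc of a letter $\X_i$ or $\E_i$, keep one such crossing or smooth it into $\E_i$. Smooth all other crossings between the graphs into parallel strands, and keep the nodes in the discs. Lemma \ref{brusotti} realizes this choice. The result is irreducible, because all crossings over the spare arc are smoothed.
\end{proof}

\paragraph{Curls.}
To \emph{join} two neighbouring arcs is to bring them together and create a node. A \emph{curl} is a small empty circle joined to an arc. A \emph{mark} is a distinguished smooth point of a diagram. If $\Gamma$ is marked, we denote by $\Gamma^*$ the diagram obtained by adding two curls near each mark, one on each side.

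The strands of a cable use up all the available width. The purpose of the curls is to make room for new ovals without giving up any strand.

\begin{Lem}[Making room]\label{room}
There is $c_0>0$ with the following property. Let $\Gamma$ be a diagram with at least one mark, such that $\Gamma^*$ has degree $m$. Modify a $\lambda$-cable of $\Gamma$ by inserting
\begin{itemize}
\item words along the edges;
\item near the marks, on individual strands, tangles of width at most $\lambda/2$ with one end on each side.
\end{itemize}
If the nodes of $\Gamma$, its marks and the inserted events number at most $c_0m^2$ in total, the resulting diagram has degree $\lambda m$.
\end{Lem}

\begin{proof}
Put $r=\lambda/2$. Cable $\Gamma^*$ with the given parameters at the nodes of $\Gamma$, and with the parameter $r+\frac12$ at the curls. At each curl, the $r$ strands on its side make a detour along it, around $r$ concentric circles. Every strand passing a mark makes such a detour along one of the two curls.

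Consider a curl, and number the strands along it from the outside. Let $W$ be the tangle on $r$ strands which contains, one after another, the insertions required on the strands making this detour. Its width is at most $\lambda$. Insert $A_rWB_r$ along the curl.

The strand $r$ now turns back at the first cap. It runs successively along the circles numbered $r+1,\dots,\lambda$, and then enters $W$ in position $r$. All the circles have thus been absorbed into one simple arc. Since the curl surrounds nothing, this arc can be straightened and the detour retracted. What remains is the cable of $\Gamma$ with $W$ inserted.

Lemma \ref{words} turns each $A_rWB_r$ into a word, and Lemma \ref{cabling} applies if $c_0$ is small enough.
\end{proof}

\subsection{Weighted diagrams and grafts}

A \emph{weighted diagram of multiplicity $M$} is a diagram with a choice of $M$-cable whose parameters are all non-integral. This cable is a union of disjoint ovals, which we call the \emph{expansion}. The same terms apply to tangles.

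When two arcs are joined, the parameter of the new node amounts to an integer $0\leq g\leq M$. The $g$ strands of each arc nearest to the other arc are connected by nested bands, and the remaining strands are untouched. For $g=0$ the expansion does not change, and we call the node a \emph{tie}.

\paragraph{Lowering the multiplicity.}
Suppose that $M=\lambda M'$. Write each parameter as $\nu=(i-1)M'+\nu'$, with $i\in\{1,\dots,\lambda\}$ and $\frac12\leq\nu'\leq M'+\frac12$. Take the $\lambda$-cable with the parameters $i$, and give its surviving nodes the parameters $\nu'$. We get a weighted diagram of multiplicity $M'$ with the same expansion and the same number of nodes. We call it a \emph{refinement}.

\begin{Lem}[Grafting a tree]\label{graft}
Let $\tau$ be a tree with $k$ leaves and height at most $4M$, and let $0\leq g\leq M$. There is a connected, marked, weighted tangle of multiplicity $M$, with one end on each side, such that:
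\begin{enumerate}
\item its expansion consists of $M$ parallel strands and of ovals having exactly $g$ strands above them;
\item these ovals form a tree with $\tau$ as an initial subtree, and each of them passes by a mark;
\item after adding the curls, it has width at most $13$ and $O(k)$ events.
\end{enumerate}
\end{Lem}

\begin{proof}
Add a chain of $g$ ancestors above the root of $\tau$. Define the depth of a vertex as the number of its ancestors, itself included. Let $a_1,\dots,a_k\leq 5M$ be the depths of the leaves in depth-first order. Let $b_i<\min(a_i,a_{i+1})$ be the depth of the last common ancestor of the leaves $i$ and $i+1$. These numbers determine the tree, and increasing $a_i$ prolongs the leaf $i$ by a chain.

Let $U$ be the function with slopes $\pm1$ which starts and ends at $0$, and has successive local maxima $\lceil a_i/M\rceil+\frac12$ separated by local minima $s_i=\lfloor b_i/M\rfloor+1$. Consider the diagram
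\[
\Delta=\bigcup_{s=1}^{5}\{\,|y|=U(x)-s\,\},
\]
with its corners rounded. It has one node at each of these minima, on the level $s_i$. Weight this node so that $b_i-(s_i-1)M$ strands pass above it and as many below, while the others turn back.

The level $s$ expands into ovals of depths $(s-1)M+1,\dots,sM$. The ovals passing over the $i$-th minimum have depths $1,\dots,b_i$. So $\Delta$ expands into our tree, with each $a_i$ rounded up to a multiple of $M$.

Above each maximum of $U$, tie consecutive strands of $\Delta$ and mark each strand. Every oval of the expansion now passes by a mark. The level $1$ is connected, so $\Delta$ becomes connected.

Finally, place $\Delta$ above a horizontal strand, and join this strand to the level $1$ with $g$ bands. The $g$ added ancestors are absorbed by the $g$ upper strands, which gives 1 and 2. A vertical line meets the horizontal strand once, $\Delta$ at most ten times, and at most one curl. Each leaf accounts for $O(1)$ events, which gives 3.
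\end{proof}

\subsection{Realization of a forest and the gap between the degrees}

\begin{Prop}\label{realization}
There is a constant $C_0$ such that every nonempty forest $F$ is the forest of a nonsingular real projective curve of degree $d$, for every $d\geq C_0D(F)$.
\end{Prop}

\begin{proof}
\emph{0/ The scales.}
Write $D=D(F)$, and let $J$ be minimal with $\lambda^J\geq 8D$. For $0\leq j\leq J$, put $M_j=\lambda^{J-j}$, and let $F_j$ be the initial subforest of the ovals of height greater than $M_j/8$. Heights are at most $D$, so $F_0$ is empty, while $F_J=F$. The leaves of $F_j$ are the ovals of height $\lfloor M_j/8\rfloor+1$. Their number $k_j$ therefore satisfies
\[
k_j\leq 64D^2/M_j^2\leq\lambda^{2j}.
\]
We construct connected, marked, weighted diagrams $\Gamma_j$ of multiplicity $M_j$ such that:
\begin{itemize}
\item[(a)] $F_j$ is an initial subforest of the forest of the expansion;
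\item[(b)] every oval of the expansion passes by a mark.
\end{itemize}

\emph{1/ The diagrams.}
Let $\Gamma_0$ be a circle with one mark. Given $\Gamma_j$, take a refinement. Over each edge of $\Gamma_j$, insert the word $\X_1\cdots\X_{\lambda-1}$ and weight its nodes as ties. At each mark of $\Gamma_j$, mark all $\lambda$ strands. The new diagram is connected, has the same expansion, and satisfies (b).

Let $\tau$ be a component of $F_{j+1}\setminus F_j$. Its height is at most $M_j/8=4M_{j+1}$. It has to be placed in a specific region of the complement of the expansion: the one just inside its parent, or the unbounded one if it has no parent.

Some oval borders this region, and by (b) it passes by a mark of $\Gamma_j$. Near this mark, the region is one of the $M_{j+1}+1$ gaps determined by the expansion of one strand of the refinement. On that strand we insert the tangle of Lemma \ref{graft} for this gap. Doing so for every $\tau$ gives $\Gamma_{j+1}$, which is connected and satisfies (a) and (b).

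\emph{2/ Their sizes.}
Let $s_j$ be the total number of nodes and marks of $\Gamma_j$. A connected diagram with $\delta$ nodes has at most $2\delta+1$ edges. So $s_0=1$ and
\[
s_{j+1}\leq 2\lambda s_j+O(k_{j+1}).
\]
As $2\lambda<\lambda^2$, we get $s_j=O(\lambda^{2j})$. Moreover, $\Gamma_{j+1}^*$ is obtained from a $\lambda$-cable of $\Gamma_j$ by insertions of the kinds allowed in Lemma \ref{room}. They have $O(s_j+k_{j+1})=O(\lambda^{2j})$ events in total.

\emph{3/ Their degrees.}
The diagram $\Gamma_0^*$ has degree $m_0$ for every even $m_0\geq6$. Indeed, take the curve $x^{m_0-4}+y^{m_0-4}=1$ and two small disjoint circles, each crossing it twice. Smoothing one node on each circle gives a curl on whichever side we choose, and the result is irreducible by Lemma \ref{brusotti}.

Fix $m_0$ large enough for the counts of step 2 to total at most $c_0(m_0\lambda^j)^2$. This choice depends neither on $j$ nor on $F$. By Lemma \ref{room} and induction, $\Gamma_j^*$ has degree $m_0\lambda^j$.

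\emph{4/ Removing the surplus.}
Since $M_J=1$, the expansion of $\Gamma_J$ is just a smoothing of all its nodes. Its forest contains $F$ as an initial subforest. If it is larger than $F$, it has an empty oval $O$ not belonging to $F$. As $\Gamma_J$ is connected, some smoothed node lies between $O$ and another oval. Switching this smoothing absorbs $O$ into the other oval and leaves the rest of the forest unchanged. Repeating, we reach a smoothing of $\Gamma_J$ with forest $F$.

The curls of $\Gamma_J^*$ are absorbed in the same way. Lemma \ref{brusotti} then gives an admissible polynomial of degree $m_0\lambda^J\leq 8\lambda m_0D$ whose real zero set is nonsingular and has forest $F$. To reach a larger degree $d$, homogenize and multiply by a power of $x^2+y^2+z^2$, and by $z$ if $d$ is odd. A small generic perturbation makes the complex curve nonsingular.
\end{proof}

\begin{Thm}\label{gap}
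There is $c>0$ such that, for every large $d$, some nonsingular real curve of degree $d$ has a forest $F$ with $t(F)\geq c\,d\sqrt{\log d}$.
\end{Thm}

\begin{proof}
Let $J$ be maximal with $C_02^{J+1}\leq d$. Let $F$ consist of mutually exterior nests, $4^{J-i}$ of them of depth $2^i$ for each $0\leq i\leq J$. Then
\[
n_h=\sum_{2^i\geq h}4^{J-i}\leq\frac43\cdot\frac{4^J}{h^2}
\qquad\text{and}\qquad
\Phi(F)=(J+1)\,4^J .
\]
So $D(F)\leq2^{J+1}$, and $F$ is realized in degree $d$ by Proposition \ref{realization}. On the other hand, Theorem \ref{restriction} gives $t(F)\geq10^{-4}\,2^J\sqrt{J+1}$.
\end{proof}

\section{Enumeration of forests and of isotopy types}

We now show that the condition $D(F)^2=O(N)$ retains the full exponential growth rate of forests with $N$ ovals, whereas the condition $\Phi(F)=O(N)$ does not.

\subsection{Forests with few ovals of each height}

\paragraph{The series of rooted trees.}
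Write $|\tau|$ for the number of vertices of a rooted tree. The series $T(x)=\sum_\tau x^{|\tau|}=\sum_nT_nx^n$ satisfies P\'olya's equation
\[
T(x)=xE(x)\,e^{T(x)},\qquad\text{where}\quad E(x)=\exp\sum_{k\geq2}\frac{T(x^k)}{k}.
\]
Its radius of convergence is $\rho=0.338\dots$, and we have $T(\rho)=1$ and $T_n\sim b\,n^{-3/2}\rho^{-n}$ for some $b>0$ (Otter \cite{Ott48}, see also \cite[VII.5]{FS09}). The function $E$ is analytic for $|x|<\sqrt\rho$. Adding a root identifies forests with $n$ vertices and trees with $n+1$ vertices.

\begin{Prop}\label{many}
There is a constant $C_1$ such that the number of forests with at most $N$ vertices and $D(F)\leq C_1\sqrt N$ is $\rho^{-N}e^{o(N)}$.
\end{Prop}

\begin{proof}
Only the lower bound needs a proof. For real $h>0$, let $X_h$ count the vertices of height at least $h$. Since $n_h$ is non-increasing, we have $X_{h/2}\geq hn_h/2$. So it suffices to find enough forests with $X_h=O(N/h)$ for all $h$.

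\emph{1/ The height of a tree.}
For an integer $h\geq1$, let $T_{\geq h}$ be the series of the trees of height at least $h$, and put $\epsilon_h=T_{\geq h}(\rho)$. We need the estimate $\epsilon_h\leq4/h$; much finer ones are known \cite{DG10}. Decomposing at the root, and using $T_{\geq h}(\rho^k)\leq\rho^{(k-1)h}\epsilon_h$, we get
\[
1-\epsilon_{h+1}=\exp\Big(-\sum_{k\geq1}\frac{T_{\geq h}(\rho^k)}{k}\Big)\geq\exp\big(-(1+\rho^h)\epsilon_h\big).
\]
Put $\pi_h=\prod_{1\leq i<h}(1+\rho^i)$, which is less than $2$. The inequality $1/(1-e^{-s})\geq1/s+1/2$ gives $\pi_{h+1}/\epsilon_{h+1}\geq\pi_h/\epsilon_h+1/2$, and the estimate follows.

\emph{2/ A first moment.}
Let $G_h(x)=\sum_\tau X_h(\tau)x^{|\tau|}$. The trees whose root carries at least $k$ copies of a given tree $\sigma$ have series $x^{k|\sigma|}T(x)$. Hence
\[
(1-T(x))\,G_h(x)=T_{\geq h}(x)+T(x)\sum_{k\geq2}G_h(x^k).
\]
For $0<x<\rho$ the right-hand side is at most $4/h+2\sum_{n\geq h}n\rho^n=O(1/h)$. For $h=1$ it is at least $T(x)$.

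Fix $x<\rho$ with $T(x)\geq\frac12$, and draw a tree $\tau$ with probability $x^{|\tau|}/T(x)$. Its mean size $\mu=G_1(x)/T(x)$ tends to infinity as $x\to\rho$. We have just shown that the mean of $X_h$ is at most $C\mu/h$, for a constant $C\geq1$ independent of $x$ and $h$.

\emph{3/ Many independent trees.}
Draw $k$ such trees independently. With probability tending to $1$ as $k\to\infty$,
\begin{equation}\label{typical}
(\mu-1)k\leq\sum_i|\tau_i|\leq(\mu+1)k
\qquad\text{and}\qquad
\sum_iX_h(\tau_i)\leq\frac{2C\mu k}{h}\quad\text{for all }h>0 .
\end{equation}
Indeed, it is enough to treat integer $h$. For $h>H$ we have $hX_h(\tau)\leq|\tau|^2\,\mathbf 1_{|\tau|>H}$, and the right-hand side has mean less than $1$ if $H$ is large. So finitely many applications of the law of large numbers suffice.

A sequence satisfying \eqref{typical} has probability at most $2^k\rho^{(\mu-1)k}$. For large $k$, there are therefore at least $2^{-k-1}\rho^{-(\mu-1)k}$ such sequences.

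\emph{4/ From the sequence to a single tree.}
Given trees $L$ and $R$, form a tree whose root has two children. The first child carries $L$, and the second carries $R$ and one extra leaf. This tree determines the ordered pair $(L,R)$. Cutting a sequence in halves recursively, we encode sequences of length $k$ injectively by trees, with a skeleton of $4(k-1)$ added vertices.

The heights of the added vertices, computed in the skeleton alone, have sum $O(k)$. So $O(k/h)$ of them have skeleton height at least $h/2$. Any other added vertex of height at least $h$ lies at distance less than $h/2$ above the root of some $\tau_i$ of height greater than $h/2$. Such a tree has $X_{h/4}(\tau_i)\geq h/4$, so it accounts for at most $2X_{h/4}(\tau_i)$ added vertices.

Take $k=\lfloor N/(\mu+5)\rfloor$. By \eqref{typical}, the resulting trees have at most $N$ vertices and satisfy $X_h=O(N/h)$, with a constant independent of $x$. Their number has exponential growth rate at least
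\[
\frac{(\mu-1)\log(1/\rho)-\log2}{\mu+5},
\]
which tends to $\log(1/\rho)$ as $x\to\rho$.
\end{proof}

\subsection{Forests allowed by the restriction}

\begin{Prop}\label{few}
For every $K>0$ there is $\delta>0$ such that the number of forests with $n$ vertices and $\Phi(F)\leq Kn$ is $O(\rho^{-n}e^{-\delta n})$.
\end{Prop}

\begin{rem}[Related methods]
We explore a tree by climbing from a vertex towards the root, as in Aldous' study of fringe subtrees \cite{Ald91}. We then perturb P\'olya's equation by a second variable. Kharlamov and Orevkov \cite{KO04} used such a variable, marking the leaves, to measure the effect of Arnold's inequalities.
\end{rem}

\begin{proof}
\emph{0/ Thin subtrees.}
Put $\kappa=1+\rho E'(\rho)/E(\rho)$ and $\eta=1/(8\kappa)$. Call a tree $\tau$ \emph{thin} if $\hgt(\tau)^2\geq K|\tau|/\eta$. Let $\A$ be the set of thin trees with at most $n_*$ vertices, where $n_*$ is chosen below.

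A vertex of a tree is \emph{special} if the subtree formed by it and all its descendants belongs to $\A$. Let $m(\tau)$ count the vertices which are special or have a special ancestor. Let $u(\tau)$ be $m(\tau)$ minus the sum of $m$ over the subtrees carried by the root. It vanishes for $\tau\notin\A$. For $\tau\in\A$, it counts the vertices whose path to the root contains no special vertex other than the root.

Let $\tau$ be obtained by adding a root to a forest $F$ with $n\geq n_*$ vertices. This root is not special, and the outermost special vertices are mutually exterior ovals. Hence $\Phi(F)\geq Km(\tau)/\eta$. It therefore suffices to bound the number of trees with $m(\tau)\leq\eta|\tau|$.

\emph{1/ Climbing leads to a thin subtree.}
We claim that, for $n_*$ large enough,
\begin{equation}\label{toll}
\sum_{\tau\in\A}u(\tau)\,\rho^{|\tau|}\geq\frac12 .
\end{equation}
Since $T(\rho)=1$, we may draw independent trees $\sigma_1,\sigma_2,\dots$ with law $\rho^{|\sigma|}$. Put $\tau_1=\sigma_1$, and obtain $\tau_{i+1}$ by attaching $\tau_i$ as an additional subtree to the root of $\sigma_{i+1}$. Distinguish in $\tau_i$ the root of $\sigma_1$. This gives a bijection between finite sequences $(\sigma_1,\dots,\sigma_i)$ and isomorphism classes of trees with a distinguished vertex. The probability of a given initial sequence is $\rho^{|\tau_i|}$.

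The height of $\tau_i$ is at least $i$. Its size is a sum of $i$ independent variables whose tails are asymptotic to a constant times $n^{-1/2}$. So $|\tau_i|/i^2$ converges in distribution to a stable law of index $\frac12$, whose density is positive on $(0,\infty)$; see \cite[XIII.6]{Fel71}. The event that $|\tau_i|\leq\eta i^2/K$ for infinitely many $i$ thus has positive probability. By the Hewitt--Savage zero-one law \cite[IV.6]{Fel71}, it has probability $1$.

So for large $n_*$, some $\tau_i$ belongs to $\A$ with probability at least $\frac12$. At the first such index, the distinguished vertex is one of those counted by $u(\tau_i)$. Summing over the possible pointed trees gives \eqref{toll}.

\emph{2/ Perturbing the equation.}
For small $s\geq0$, put $x=\rho e^{2\eta s}$ and
\[
Y_n=\sum_{|\tau|\leq n}x^{|\tau|}e^{-sm(\tau)},
\qquad
R(s)=\sum_{\tau\in\A}x^{|\tau|}e^{-sm(\tau)}\big(e^{su(\tau)}-1\big).
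\]
For $n\geq n_*$, the quantity $Y_{n+1}+R(s)$ is the sum of $x^{|\tau|}e^{-s(m(\tau)-u(\tau))}$ over the trees with at most $n+1$ vertices. Each term is $x$ times the product of the terms of $Y_n$ given by the subtrees carried by the root. Summing over all multisets of trees with at most $n$ vertices, we get
\[
Y_{n+1}\leq xE(x)\,e^{Y_n}-R(s).
\]
The function $s\mapsto e\,xE(x)-R(s)$ equals $1$ at $s=0$. By \eqref{toll}, its derivative there is at most $2\eta\kappa-\frac12=-\frac14$. Moreover, $Y_{n_*}<1$ at $s=0$.

Fix $s>0$ so small that this function and $Y_{n_*}$ are both at most $1$. By induction, $Y_n\leq1$ for all $n$. The number of trees with $n$ vertices and $m(\tau)\leq\eta n$ is therefore at most $x^{-n}e^{s\eta n}=\rho^{-n}e^{-s\eta n}$.
\end{proof}

\subsection{Proportion of patchworked types in a given degree}

\begin{Thm}\label{rare}
There is $\alpha_0>0$ such that the following holds for all $0<\alpha\leq\alpha_0$ and $K\geq 1$. Among the isotopy types of nonsingular curves of degree $d$ with at most $\alpha d^2$ ovals, the proportion with $t(F)\leq Kd$ is at most $e^{-cd^2}$ for large $d$, where $c=c(\alpha,K)>0$.
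\end{Thm}

\begin{proof}
Take $\alpha_0=(C_0C_1)^{-2}$, and put $N=\lfloor\alpha d^2\rfloor$. By Proposition \ref{realization}, all nonempty forests counted in Proposition \ref{many} are realized in degree $d$. So there are $\rho^{-N}e^{o(N)}$ isotopy types of degree $d$ with at most $N$ ovals.

Among them, $O(\rho^{-N/2})$ have at most $N/2$ ovals. Suppose that $F$ has $n>N/2$ ovals and $t(F)\leq Kd$. Theorem \ref{restriction} gives $\Phi(F)\leq10^8K^2d^2\leq K'n$, where $K'$ depends only on $\alpha$ and $K$. By Proposition \ref{few}, there are $O(N\rho^{-N}e^{-\delta N/2})$ such forests. Both counts are exponentially smaller than the total.
\end{proof}

\begin{rem}[General patchworking]
Theorems \ref{gap} and \ref{rare} use T-curves only through the bound $\Phi(F)=O(d^2)$. By Corollary \ref{cells}, they also hold for patchworks of arbitrary charts on cells of area at most $A$, with the constants $c$ depending on $A$.
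\end{rem}

\begin{quest}[What remains open]
What is the exact order of the largest $t(F)$ among curves of degree $d$? Does the proportion of T-curves tend to zero when no bound is put on the number of ovals? Our count does not decide the second question, because it relies on algebraic curves attaining the full growth rate of forests.
\end{quest}

\end{document}
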